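\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Pure point spectrum for simple Lie groups]{Ergodic actions of simple Lie groups with pure point spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Halmos, von Neumann and Mackey, an ergodic action is homogeneous as soon as its Koopman representation is a sum of finite-dimensional representations. We show that this does not extend to sums of arbitrary irreducible representations of a simple Lie group. For every $n\geq 2$, the group $\mathrm{SO}_0(n,1)$ has an ergodic probability preserving action whose Koopman representation is a direct sum of irreducible representations, and which is not a factor of any inverse limit of homogeneous actions. On the other hand, for every simple Lie group with a discrete series, such an action is transitive if the multiplicities are finite.
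\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a second countable locally compact group. By a \emph{$G$-space} we mean a standard probability space $(X,\mu)$ with a measure preserving Borel action of $G$ on the right. Its \emph{Koopman representation} is given on $L^2(X,\mu)$ by $(U_X(g)f)(x)=f(xg)$.

\begin{definition}\label{Def}
(i) A $G$-space $X$ has \emph{pure point spectrum} if $U_X$ is a direct sum of irreducible representations, of arbitrary dimensions.

\noindent
(ii) An ergodic $G$-space is \emph{homogeneous} if it is isomorphic to a space $(\Lambda\bs H,\nu)$ of the following kind: $H$ is a second countable locally compact group, $\Lambda$ is a closed subgroup, $G$ acts through a continuous homomorphism $G\to H$, and $\nu$ is any ergodic $G$-invariant probability measure.

\noindent
(iii) An ergodic $G$-space is \emph{pro-homogeneous} if its $\sigma$-algebra is generated by homogeneous factors. The factors of pro-homogeneous $G$-spaces will be called \emph{algebraic}.
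\end{definition}

When $G$ is abelian, an ergodic $G$-space with pure point spectrum is a rotation on a compact group; this is the theorem of Halmos and von Neumann \cite{HvN}. Mackey \cite{Mackey} proved, for arbitrary $G$, that an ergodic $G$-space is homogeneous, with $H$ compact, if $U_X$ is a sum of \emph{finite-dimensional} representations (see \cite{HK} for a recent account).

From now on, $G$ is a connected noncompact simple Lie group with trivial center, and $K$ is a maximal compact subgroup. Mackey's theorem is empty for such a group, whose finite-dimensional unitary representations are all trivial. Yet $G$ has many actions with pure point spectrum in the sense of Definition~\ref{Def}. The first examples are the quotients $\Gamma\bs G$ by cocompact lattices \cite{GGP}. One may next take $\Lambda\bs(G\times H')$, where $H'$ is locally compact and $\Lambda$ is a cocompact lattice of $G\times H'$. These spaces include the compact adelic quotients, and they account for the pure point spherical diffraction of uniform model sets \cite{BHP}. Finally, one may pass to inverse limits and to factors.

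All these examples are algebraic. The extension of the Halmos--von Neumann theorem to $G$ amounts to the following question.

\medskip
\centerline{\emph{Is every ergodic $G$-space with pure point spectrum algebraic?}}
\medskip

The closest result known to us is Adve's converse theorem for the hyperbolic bootstrap \cite{Adve}. It characterizes the spaces $L^2(\Gamma\bs \mathrm{PSL}_2(\R))$, with $\Gamma$ cocompact, among unitary representations carrying an equivariant multiplication. No underlying $G$-space is assumed there. In exchange, only finitely many irreducible summands are allowed to have their Casimir eigenvalue in a given bounded set. (Our pure point spectrum is called \emph{countable spectrum} in \cite{Adve}.)

We answer the question in the negative.

\begin{thmx}\label{ThmA}
Let $G=\mathrm{SO}_0(n,1)$ with $n\geq 2$. More generally, let $G$ have real rank one and contain a cocompact lattice which maps onto the free group of rank two. Then there exists an ergodic $G$-space $X$ which has pure point spectrum and is not algebraic. The space $X$ is compact and metrizable, and the action is continuous.
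\end{thmx}

Lattices as in the statement exist in $\mathrm{SO}_0(n,1)$ by a theorem of Lubotzky \cite{Lubotzky}. They also exist in $\mathrm{PU}(2,1)$, thanks to Livn\'e's fibrations (see \cite{Deraux}).

The space $X$ is a skew product in the sense of Anzai \cite{Anzai}. Its fibre is a circle and its base is a \emph{solenoid}
$$S=\varprojlim M_k,\qquad M_k=\Gamma_k\bs G,$$
attached to a decreasing sequence $\Gamma_1\supset\Gamma_2\supset\cdots$ of cocompact lattices. (For the untwisted Laplacian on solenoids, see \cite{Lei}.) The cocycle is a rapidly convergent limit of cocycles defined on the $M_k$. Preserving eigenvectors along such a limit is an idea from the theory of limit-periodic Schr\"odinger operators; compare \cite{Poeschel}. In our setting the lattice is rigid for $n\geq3$, and some eigenvalues may be insensitive to all the available perturbations. We therefore build the tower of lattices together with the cocycle, so as to avoid resonances, and we treat the immobile eigenvalues separately.

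To distinguish $X$ from all algebraic $G$-spaces at once, we use the following consequence of Ratner's measure classification. Denote by $E_k$ the orthogonal projection of $L^2(S)$ onto $L^2(M_k)$.

\begin{proposition}\label{Prop}
Let $Z$ be a pro-homogeneous $G$-space having a solenoid $S$ as a factor. Let $f$ be a measurable function of modulus one on $Z$, and assume that $\varphi_g:=(U_Z(g)f)\,\overline f$ belongs to $L^2(S)$ for every $g\in G$. Then
$$\lim_{k\to\infty}\ \sup_{g\in G}\ \Vert \varphi_g-E_k\varphi_g\Vert_2=0 .$$
\end{proposition}

The answer changes if the multiplicities are required to be finite, at least when $G$ has a discrete series, that is, when $G$ and $K$ have the same rank.

\begin{thmx}\label{ThmB}
Assume that $G$ has a discrete series, and let $X$ be an ergodic $G$-space which is not essentially transitive. Then every discrete series representation whose Harish-Chandra parameter is far enough from the walls occurs in $L^2(X)$ with infinite multiplicity.
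\end{thmx}

\begin{corx}\label{CorC}
Assume that $G$ has a discrete series. An ergodic $G$-space has pure point spectrum with finite multiplicities if and only if it is isomorphic to a point or to $\Gamma\bs G$ for a cocompact lattice $\Gamma$.
\end{corx}

For $\mathrm{SO}_0(2m,1)$ and $\mathrm{PU}(2,1)$, the question is thus decided both with and without the assumption of finite multiplicities. We do not know whether an example as in Theorem~\ref{ThmA} exists for a group with property (T). Our method cannot produce one, since ergodic distal actions of Kazhdan lattices are compact \cite{IT}.

Sections~\ref{S:A}, \ref{S:Prop} and \ref{S:B} contain the proofs of Theorem~\ref{ThmA}, of Proposition~\ref{Prop}, and of Theorem~\ref{ThmB} with its corollary. In Section~\ref{S:Ex} we spell out the results for $\mathrm{PSL}_2(\R)$.

\section{Proof of Theorem~\ref{ThmA}}\label{S:A}

Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition. Choose a basis $Y_1,\dots,Y_d$ of $\mathfrak g$ which is adapted to it and orthonormal for the usual inner product. We view the $Y_j$ as left invariant vector fields. Let $p$ be the heat kernel at time one of the operator $D=\sum_j Y_j^2$; it is a probability density on $G$. For a unitary representation $U$ of $G$, set
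$$A(U)=\int_G p(g)\,U(g)\,dg .$$
By \cite{Nelson}, the operator $dU(D)$ is essentially self-adjoint, and $A(U)$ is the exponential of its closure. In particular, $A(U)$ is a positive injective contraction.

Fix a cocompact lattice $\Gamma$ with a surjective homomorphism $\Gamma\to F$, where $F$ is free of rank two. Let $F'$ be a subgroup of finite index in $F$, and $\Gamma'$ its inverse image in $\Gamma$. Homomorphisms defined on $F'$ will also be regarded as homomorphisms on $\Gamma'$. For $\eta\in\Hom(F',\R)$, let
$$\Spec(F',\eta)\subset(0,1]$$
be the set of eigenvalues of $A(\Ind_{\Gamma'}^G e^{i\eta})$. This operator is compact, because $D$ is elliptic and $\Gamma'\bs G$ is compact. The set
$$\Sigma=\bigcup_{F'}\Spec(F',0),$$
where $F'$ runs over all subgroups of finite index in $F$, is therefore countable.

Call a smooth function $u:G\to\R$ a \emph{potential} for $\eta$ if $u(\gamma x)=\eta(\gamma)+u(x)$ for all $\gamma\in\Gamma'$ and $x\in G$. If $b\in C_c^\infty(G)$ is real and $\sum_{\gamma\in\Gamma'}b(\gamma x)=1$, then
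$$u_\eta(x)=-\sum_{\gamma\in\Gamma'}\eta(\gamma)\,b(\gamma x)$$
is a potential which depends linearly on $\eta$. A potential $u$ defines a cocycle on $\Gamma'\bs G$ and a representation on $L^2(\Gamma'\bs G)$ by
$$c_u(\Gamma'x,g)=u(xg)-u(x),\qquad (U^u(g)f)(x)=e^{ic_u(x,g)}f(xg).$$
Multiplication by $e^{iu}$ identifies $U^u$ with $\Ind_{\Gamma'}^Ge^{i\eta}$. The same formula defines $U^u$ on the $L^2$-space of every extension of $\Gamma'\bs G$.

\vskip.2cm
$\bullet$ \emph{First step.} For $\lambda>0$, let
$$V(F',\lambda)=\{\eta\in\Hom(F',\R):\lambda\in\Spec(F',\eta)\}.$$
We claim that this set is closed. Moreover, if an affine subspace $W$ of $\Hom(F',\R)$ is not contained in it, then $W\cap V(F',\lambda)$ is Lebesgue null in $W$, and is discrete when $W$ is a line.

Indeed, the operators
$$dU^{u_\eta}(D)=\sum_j\bigl(Y_j+i\,Y_ju_\eta\bigr)^2$$
on $\Gamma'\bs G$ are elliptic and self-adjoint, have a common domain, and depend polynomially on $\eta$. Near a given $\eta_0$, the Riesz projection attached to a small circle around $\log\lambda$ has finite rank and is analytic in $\eta$ (see \cite[Chapter VII]{Kato}). There, $V(F',\lambda)$ is the zero set of a real analytic function, namely the determinant of $dU^{u_\eta}(D)-\log\lambda$ on the range of this projection. As $W$ is connected, the claim follows.

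\vskip.3cm
We are going to construct subgroups of finite index $F=F_1\supset F_2\supset\cdots$, homomorphisms $\eta_k\in\Hom(F_k,\R)$, and potentials $u_k$ for $\eta_k$. We write $\Gamma_k$ for the inverse image of $F_k$, and
$$M_k=\Gamma_k\bs G,\qquad \cH_k=L^2(M_k),\qquad c_k=c_{u_k},\qquad A_k^m=A(U^{mu_k})\quad(m\in\Z).$$
The operator $A_k^m$ acts on $\cH_l$ for every $l\geq k$, compatibly with the inclusions $\cH_l\subset\cH_{l+1}$. Let $\cE_k^m$ be the finite set of its eigenvalues on $\cH_k$ which are at least $2^{-k}$.

\vskip.2cm
$\bullet$ \emph{Second step.} We claim that these data, and elements $g_k\in G$, can be chosen so that the following properties hold for all $k\geq1$ and $0<|m|\leq k$.
\begin{itemize}
\item[(a)] We have $\Vert Y_j(u_{k+1}-u_k)\Vert_\infty\leq 2^{-k}$ for every $j$.
\item[(b)] If $\lambda\in\cE_k^m\setminus\Sigma$, the $\lambda$-eigenspace of $A_k^m$ in $\cH_{k+1}$ is contained in $\cH_k$.
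\item[(c)] There are pairwise disjoint intervals $I_\lambda\subset(2^{-k-1},\infty)$, for $\lambda\in\cE_k^m$, with $\lambda\in I_\lambda$ and with the following property. For every subset $B$ of $\cE_k^m$, setting $I_B=\bigcup_{\lambda\in B}I_\lambda$, we have
$$\Vert \one_{I_B}(A_{k+1}^m)-\one_B(A_k^m)\Vert\leq 2^{-k}\qquad\text{on }\cH_{k+1}.$$
\item[(d)] An eigenvalue of $A_{k+1}^m$ on $\cH_{k+1}$ which lies in $I_\lambda\cap\Sigma$ is equal to $\lambda$.
\item[(e)] We have $\Vert E_k(e^{imc_l(\cdot,\,g_k)})\Vert_2<1/2$ for every $l>k$.
\end{itemize}

Indeed, start with $\eta_1=0$ and $u_1=0$. Suppose that $F_k$, $\eta_k$, $u_k$ and $g_1,\dots,g_{k-1}$ have been chosen.

\smallskip
\emph{Choice of $F_{k+1}$.} Consider the finitely many pairs $(m,\lambda)$ with $0<|m|\leq k$ and $\lambda\in\cE_k^m\setminus\Sigma$. For each of them, $0\notin V(F_k,\lambda)$, by the definition of $\Sigma$. By the first step, the union $V$ of the translates $V(F_k,\lambda)-m\eta_k$ is a closed null set. The real multiples of surjective homomorphisms $F_k\to\Z$ are dense in $\Hom(F_k,\R)$. So there is a surjective homomorphism $a:F_k\to\Z$ such that the line $\R a$ is not contained in $V$.

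By the first step again, the set $\{t\in\R:2\pi ta\in V\}$ is closed and discrete. It is invariant under $\Z$, hence finite modulo $\Z$. The sets $\{j/N:0<j<N\}$ are pairwise disjoint as $N$ runs over the primes. We can therefore fix a prime $N\geq5$ such that
$$2\pi ja/N\notin V\qquad\text{for }0<j<N.$$
Set $F_{k+1}=a^{-1}(N\Z)$. On $\cH_{k+1}$, the representation $U^{mu_k}$ is equivalent to
$$\bigoplus_{j=0}^{N-1}\Ind_{\Gamma_k}^G e^{i(m\eta_k+2\pi ja/N)},$$
and the summand $j=0$ corresponds to $\cH_k$. This proves (b).

\smallskip
\emph{Choice of $u_{k+1}$.} For each $m$ with $0<|m|\leq k$, choose pairwise disjoint compact intervals $I_\lambda\subset(2^{-k-1},\infty)$, for $\lambda\in\cE_k^m$. We require that $\lambda$ be interior to $I_\lambda$, and that it be the only eigenvalue of $A_k^m$ on $\cH_{k+1}$ in $I_\lambda$. We will set
$$\eta_{k+1}=\eta_k|_{F_{k+1}}+\zeta,\qquad u_{k+1}=u_k+u_\zeta$$
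for a suitable $\zeta\in\Hom(F_{k+1},\R)$.

By dominated convergence, $A_{k+1}^m$ tends to $A_k^m$ in norm as $\zeta\to0$. Hence (a) and (c) hold for all small $\zeta$. The finitely many inequalities (e) which involve $g_1,\dots,g_{k-1}$ hold for $c_k$ and are strict, so they hold for $c_{k+1}$ when $\zeta$ is small.

For $\delta\in F_k$ and $\eta\in\Hom(F_{k+1},\R)$, write $\eta^\delta(\gamma)=\eta(\delta\gamma\delta^{-1})$. Among the small $\zeta$, we choose one such that, for every $m\neq0$:
\begin{itemize}
\item[(G1)] if $\lambda'\in\Sigma$ and $m\eta_{k+1}\in V(F_{k+1},\lambda')$, then $V(F_{k+1},\lambda')$ is the whole space $\Hom(F_{k+1},\R)$;
\item[(G2)] if $\delta\in F_k\setminus F_{k+1}$, the character $e^{im(\eta_{k+1}^\delta-\eta_{k+1})}$ of $F_{k+1}$ is nontrivial.
\end{itemize}
Almost every $\zeta$ satisfies (G1), by the first step and the countability of $\Sigma$. As for (G2), the element $\delta$ generates $F_k/F_{k+1}$. So the kernel of $\eta\mapsto\eta^\delta-\eta$ is the space of $F_k$-invariant homomorphisms, which is $\Hom(F_k,\R)$. By Schreier's formula, the rank of $F_{k+1}$ is larger than that of $F_k$. Hence this linear map is nonzero, and (G2) fails only on countably many proper affine subspaces.

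Property (d) now follows. If $\lambda'\in I_\lambda\cap\Sigma$ is an eigenvalue of $A_{k+1}^m$ on $\cH_{k+1}$, then by (G1) it is an eigenvalue of $A_k^m$ on $\cH_{k+1}$. Thus $\lambda'=\lambda$.

\smallskip
\emph{Choice of $g_k$.} Write $u=u_{k+1}$, and $u^\delta(x)=u(\delta x)$ for $\delta\in\Gamma_k$; this is a potential for $\eta_{k+1}^\delta$. On $\cH_{k+1}$, the projection $E_k$ is the average over the deck group $\Gamma_k/\Gamma_{k+1}$. Therefore
$$\Vert E_k(e^{imc_{k+1}(\cdot,\,g)})\Vert_2^2=\frac1N\sum_{\delta\in\Gamma_k/\Gamma_{k+1}}\bigl\langle U^{m(u^\delta-u)}(g)\one,\one\bigr\rangle .$$
For $\delta\notin\Gamma_{k+1}$, the representation $U^{m(u^\delta-u)}$ is induced from a nontrivial character, by (G2), and so has no nonzero invariant vector. By the Howe--Moore theorem \cite{HM}, its coefficients vanish at infinity. The right-hand side thus tends to $1/N<1/4$ as $g\to\infty$. Any $g_k$ outside a large compact set satisfies (e) for $l=k+1$. This completes the induction.

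\vskip.3cm
Let $S=\varprojlim M_k$, with its invariant probability measure. This $G$-space is ergodic and pro-homogeneous, and $\cH:=L^2(S)$ is the closure of $\bigcup_k\cH_k$. By (a), the cocycles $c_k$ converge, uniformly on compact subsets of $S\times G$, to a continuous cocycle $c$. We define
$$X=S\times\R/2\pi\Z,\qquad (x,t)g=(xg,\,t+c(x,g)),$$
and equip $X$ with the product measure. Fourier expansion in $t$ gives $U_X=\bigoplus_{m\in\Z}U_m$, where $U_m$ acts on $\cH$ by
$$(U_m(g)f)(x)=e^{imc(x,g)}f(xg).$$

In the next three steps, we fix $m\neq0$ and omit it from the notation. We regard $A_k$ as an operator on $\cH$ and set $A=A(U_m)$. By dominated convergence, $\Vert A_k-A\Vert\to0$. Let $P$ be the orthogonal projection onto the orthogonal complement of all the eigenvectors of $A$. Our aim is to show that $P=0$.

For $k\geq|m|$, let $\mathcal W_k$ be the sum of the eigenspaces of $A_k$ in $\cH_k$ for the eigenvalues in $\cE_k\setminus\Sigma$. Let $\mathcal W'_k$ be the corresponding sum for the eigenvalues in $\cE_k\cap\Sigma$.

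\vskip.2cm
$\bullet$ \emph{Third step.} We claim that $\Vert Pw\Vert\leq2^{1-k}\Vert w\Vert$ for every $w\in\mathcal W_k$.

Indeed, set $B_k=\cE_k\setminus\Sigma$. Given $B_l\subset\cE_l\setminus\Sigma$, let $B_{l+1}$ be the set of eigenvalues of $A_{l+1}$ on $\cH_{l+1}$ which lie in $I_{B_l}$, the intervals being those of stage $l$. By (c) and (d), we have $B_{l+1}\subset\cE_{l+1}\setminus\Sigma$.

Let $Q_l$ be the orthogonal projection of $\cH$ onto the sum of the eigenspaces of $A_l$ in $\cH_l$ for the eigenvalues in $B_l$. It has finite rank and commutes with $A_l$. By (b), it coincides with $\one_{B_l}(A_l)$ on $\cH_{l+1}$. Both $Q_l$ and $Q_{l+1}$ vanish on the orthogonal complement of $\cH_{l+1}$, so (c) gives
$$\Vert Q_{l+1}-Q_l\Vert\leq2^{-l}.$$
Hence the $Q_l$ converge in norm to a projection $Q$ with $\Vert Q-Q_k\Vert\leq2^{1-k}$. This projection is compact, hence of finite rank, and it commutes with $A$. Its range is then spanned by eigenvectors of $A$. So $PQ=0$ and $\Vert PQ_k\Vert\leq2^{1-k}$, as claimed.

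\vskip.2cm
$\bullet$ \emph{Fourth step.} We claim that $\Vert Pw\Vert\leq2^{2-k}\Vert w\Vert$ for every $w\in\mathcal W'_k$.

Indeed, assume that $\Vert w\Vert=1$. Set $w_k=w$ and $C_k=\cE_k\cap\Sigma$, and define for $l\geq k$
$$w_{l+1}=\one_{C_l}(A_{l+1})w_l,\qquad C_{l+1}=C_l\cap\cE_{l+1}.$$
By induction, $w_l$ belongs to $\cH_l$, has norm at most one, and satisfies $\one_{C_l}(A_l)w_l=w_l$. By (c),
$$\Vert w_l-\one_{I_{C_l}}(A_{l+1})w_l\Vert\leq2^{-l}.$$
By (d), an eigenvalue of $A_{l+1}$ on $\cH_{l+1}$ which lies in $I_{C_l}$ belongs either to $C_l$ or to $\cE_{l+1}\setminus\Sigma$. Therefore
$$\one_{I_{C_l}}(A_{l+1})w_l=w_{l+1}+v_{l+1}\qquad\text{with }v_{l+1}\in\mathcal W_{l+1},\quad\Vert v_{l+1}\Vert\leq1 .$$
The third step gives $\Vert Pv_{l+1}\Vert\leq2^{-l}$. Hence $\Vert Pw_l-Pw_{l+1}\Vert\leq2^{1-l}$, and
\begin{equation}\label{Eq1}
\Vert Pw-Pw_l\Vert\leq2^{2-k}\qquad\text{for all }l\geq k.
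\end{equation}

Let $w_\infty$ be a weak cluster point of $(w_l)_l$, and let $q(t)=\prod_{\lambda\in C_k}(t-\lambda)$. We have $q(A_l)w_l=0$ for all $l$, and $q(A_l)\to q(A)$ in norm. So $q(A)w_\infty=0$, which implies $Pw_\infty=0$. The claim follows from (\ref{Eq1}), as the norm is weakly lower semicontinuous.

\vskip.2cm
$\bullet$ \emph{Fifth step.} We claim that $P=0$.

Indeed, let $v\in\cH_j$ be a unit vector, and let $k\geq\max(j,|m|)$. The vector $\one_{[2^{-k},1]}(A_k)v$ belongs to the orthogonal sum $\mathcal W_k\oplus\mathcal W'_k$. By the two previous steps,
$$\Vert Pv\Vert\leq2^{3-k}+\Vert\one_{[0,\varepsilon]}(A_k)v\Vert\qquad\text{whenever }\varepsilon\geq2^{-k}.$$
The spectral measures of $v$ for the $A_k$ converge weakly to its spectral measure for $A$. As $[0,\varepsilon]$ is closed, we get $\Vert Pv\Vert\leq\Vert\one_{[0,\varepsilon]}(A)v\Vert$ for every $\varepsilon>0$. Since $A$ is injective, this shows that $Pv=0$. The union of the $\cH_j$ is dense in $\cH$, whence the claim.

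\vskip.2cm
$\bullet$ \emph{Sixth step.} We claim that $X$ has pure point spectrum.

Indeed, for $m\neq0$, the eigenvectors of $A(U_m)$ span a dense subspace of $\cH$, by the fifth step. The same is true for $m=0$, since $A(U_0)$ restricts to a compact operator on each $\cH_k$. By Lemma~\ref{Lem} below, every $U_m$ is a direct sum of irreducible representations.

\vskip.2cm
$\bullet$ \emph{Seventh step.} We claim that $X$ is ergodic and not algebraic.

Indeed, letting $l\to\infty$ in (e), we obtain $\Vert E_k(e^{imc(\cdot,\,g_k)})\Vert_2\leq1/2$. Hence
\begin{equation}\label{Eq2}
\Vert e^{imc(\cdot,\,g_k)}-E_k(e^{imc(\cdot,\,g_k)})\Vert_2\geq\frac12\qquad\text{for }0<|m|\leq k.
\end{equation}
Let $Z$ be a pro-homogeneous extension of $S$, and let $m\neq0$. By (\ref{Eq2}) and Proposition~\ref{Prop}, there is no function $f$ of modulus one on $Z$ such that
\begin{equation}\label{Eq3}
U_Z(g)f=e^{imc(\cdot,\,g)}f\qquad\text{for all }g\in G.
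\end{equation}

Suppose that $U_m$ has an invariant unit vector $h$ for some $m\neq0$. As $S$ is ergodic, $|h|=1$, and $f=\overline h$ satisfies (\ref{Eq3}) with $Z=S$. This is impossible, so $X$ is ergodic.

Suppose that $X$ is a factor of a pro-homogeneous $G$-space $Z$. Then the function $f(x,t)=e^{it}$, lifted to $Z$, satisfies (\ref{Eq3}) with $m=1$. This is impossible as well, and Theorem~\ref{ThmA} is proved.

\vskip.2cm
It remains to establish the lemma used in the sixth step. This is the only place where the rank of $G$ matters.

\begin{lemma}\label{Lem}
Let $G$ have real rank one, and let $U$ be a unitary representation of $G$ on a separable Hilbert space. If the eigenvectors of $A(U)$ span a dense subspace, then $U$ is a direct sum of irreducible representations.
\end{lemma}

\begin{proof}
For $\lambda>0$, let $\widehat G_\lambda$ be the set of all $\pi$ in the unitary dual $\widehat G$ such that $\lambda$ is an eigenvalue of $A(\pi)$. We first show that this set is countable.

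We have $D=\Omega+2\sum_{Y_j\in\mathfrak k}Y_j^2$, where $\Omega$ is the Casimir element. So $D$ acts on the $K$-type $\tau$ of $\pi$ by the scalar $\pi(\Omega)+\kappa_\tau$, where $\kappa_\tau$ depends only on $\tau$. As $\widehat K$ is countable, $\pi(\Omega)$ takes only countably many values on $\widehat G_\lambda$.

By Harish-Chandra's subquotient theorem, $\pi$ is infinitesimally equivalent to a subquotient of a principal series representation. The parameters of the latter are an irreducible representation $\sigma$ of a fixed compact Lie group and, since the rank is one, a single complex number $s$. This principal series representation has finite length, and with a suitable normalization of $s$ its Casimir eigenvalue is $s^2+\kappa'_\sigma$, where $\kappa'_\sigma$ depends only on $\sigma$ (see \cite{Knapp}). Each value of $\pi(\Omega)$ is therefore taken by countably many $\pi$. Thus $\widehat G_\lambda$ is countable.

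Since $G$ is of type I, the representation $U$ is a direct integral over $\widehat G$ of multiples of irreducible representations. An eigenvector of $A(U)$ for the eigenvalue $\lambda$ vanishes almost everywhere outside $\widehat G_\lambda$. There are only countably many eigenvalues. So the measure defining the direct integral is carried by a countable set.
\end{proof}

\section{Proof of Proposition~\ref{Prop}}\label{S:Prop}

We rely on two classical results. Both apply because $G$ is generated by unipotent one-parameter subgroups.
\begin{itemize}
\item[(BD)] A $G$-invariant probability measure on a Grassmannian of a finite-dimensional real representation of $G$ is carried by the $G$-fixed points. This is Furstenberg's form of the Borel density theorem \cite{Furstenberg}.
\item[(R)] Let $H$ be a connected Lie group containing $G$ as a closed subgroup, and let $\Lambda$ be a discrete subgroup of $H$. Every ergodic $G$-invariant probability measure on $\Lambda\bs H$ is the $L$-invariant probability measure on a closed orbit of some closed connected subgroup $L\supset G$. This is Ratner's theorem \cite{Ratner}.
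\end{itemize}

\vskip.2cm
$\bullet$ \emph{First step.} We claim that $Z$ is generated by an increasing sequence of homogeneous factors of the form $(\Lambda\bs H,\nu)$, with $H$ a connected Lie group and $\Lambda$ discrete.

Indeed, let $(\Lambda\bs H,\nu)$ be any homogeneous $G$-space. The group $H$ has an open almost connected subgroup, and this subgroup contains the image of $G$. By ergodicity, one of its countably many orbits carries $\nu$. So we may assume that $H$ is almost connected. By the Gleason--Yamabe theorem \cite{MZ}, there is a sequence of compact normal subgroups $N_i$, shrinking to the identity, such that the $H/N_i$ are Lie groups. The maps $\Lambda\bs H\to\Lambda N_i\bs H$ separate points, so these factors generate $\Lambda\bs H$.

The join of finitely many homogeneous factors of $Z$ is homogeneous, for the product of the corresponding groups. Hence $Z$ is generated by an increasing sequence of homogeneous factors $(\Lambda\bs H,\nu)$ in which $H$ is a Lie group.

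For such a factor, consider the equivariant map $\Lambda h\mapsto\Ad(h^{-1})\mathrm{Lie}(\Lambda)$. By (BD) and ergodicity, it is almost everywhere equal to a $G$-fixed point. After conjugating $\Lambda$, the normalizer $H'$ of the identity component $\Lambda^0$ contains the image of $G$, and $\nu$ is carried by $\Lambda\bs H'$. We replace $(H,\Lambda)$ by $(H'/\Lambda^0,\Lambda/\Lambda^0)$, and then restrict to the orbit of the identity component which carries $\nu$. The claim follows.

\vskip.2cm
$\bullet$ \emph{Second step.} Let $Z'=(\Lambda\bs H,\nu)$ be one of these factors. We claim that, for all large $k$, the conditional expectation onto the join $Z'\vee M_k$ satisfies
\begin{equation}\label{Eq4}
\mathbf E(\varphi\mid Z'\vee M_k)=E_k\varphi\qquad\text{for all }\varphi\in L^2(S).
\end{equation}

Indeed, let $\nu_k$ be the image of the measure of $Z$ in
$$\Lambda\bs H\times M_k=(\Lambda\times\Gamma_k)\bs(H\times G).$$
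It is ergodic for the diagonal copy of $G$. By (R), $\nu_1$ is the invariant measure on a closed orbit $O_1=yL$ of a closed connected subgroup $L$ of $H\times G$ which contains this copy. Let $O_k$ be the inverse image of $O_1$ in $\Lambda\bs H\times M_k$. It is a finite covering of $O_1$, and its connected components are the $L$-orbits in it. Let $\widetilde\nu_k$ be the lift of $\nu_1$ to $O_k$ which is uniform on the fibres.

We first bound the number of components of $O_k$. The projection $L\to G$ is onto. It maps the stabilizer $L_y$ into the stabilizer $\Gamma_y$ of the image of $y$ in $M_1$, which is a conjugate of $\Gamma_1$. Since $L_y$ has finite covolume in $L$, its image has finite covolume in $G$. So this image has finite index, say $r$, in $\Gamma_y$. The group $\Gamma_y$ acts transitively on the corresponding fibre of $M_k\to M_1$. Hence $L_y$ has at most $r$ orbits on this fibre, and $O_k$ has at most $r$ components.

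The number of components of $O_k$ is nondecreasing in $k$, so it is constant from some $k_0$ on. For $l\geq k\geq k_0$, the inverse image in $O_l$ of a component of $O_k$ is therefore connected.

Next, $\nu_k$ projects to $\nu_1$, so $\nu_k\leq[\Gamma_1:\Gamma_k]\,\widetilde\nu_k$. Being ergodic, $\nu_k$ is the normalized restriction of $\widetilde\nu_k$ to a $G$-invariant set of positive measure. By (R), it is also a smooth measure with positive density on a closed connected submanifold. This submanifold of $O_k$ has positive measure, hence is open, and so it is a component. Thus $\nu_k$ is the normalized restriction of $\widetilde\nu_k$ to a component of $O_k$.

Consequently, for $l\geq k\geq k_0$, the measure $\nu_l$ is the lift of $\nu_k$ which is uniform on the fibres of $M_l\to M_k$. This is (\ref{Eq4}) for $\varphi\in L^2(M_l)$. The general case follows by density.

\vskip.3cm
We can now conclude. Let $\varepsilon>0$. By the first step, we may choose $Z'$ so that $f'=\mathbf E(f\mid Z')$ satisfies $\Vert f-f'\Vert_2\leq\varepsilon$. As $|f'|\leq1$, we have
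$$\Vert\varphi_g-(U_Z(g)f')\,\overline{f'}\Vert_2\leq2\varepsilon\qquad\text{for all }g\in G.$$
So $\varphi_g$ is within $2\varepsilon$ of $L^2(Z')$, and hence of $L^2(Z'\vee M_k)$. By (\ref{Eq4}), we get $\Vert\varphi_g-E_k\varphi_g\Vert_2\leq2\varepsilon$ for all $g\in G$ and all $k\geq k_0$. Proposition~\ref{Prop} is proved.

\section{Proof of Theorem~\ref{ThmB}}\label{S:B}

We use the following facts about discrete series representations.
\begin{itemize}
\item[(D1)] If the Harish-Chandra parameter of $\pi$ is far enough from the walls, then $\pi$ is integrable, that is, its $K$-finite matrix coefficients belong to $L^1(G)$ (Trombi and Varadarajan \cite{TV}).
\item[(D2)] Let $\pi$ be integrable, with formal degree $d_\pi$, and let $v$ be a $K$-finite unit vector. Set $\psi_\pi(g)=d_\pi\overline{\langle\pi(g)v,v\rangle}$. For every unitary representation $U$, the operator $U(\psi_\pi)$ is an orthogonal projection whose rank is the multiplicity of $\pi$ in $U$. This follows from the orthogonality relations (see \cite[Chapter 14]{Dixmier}).
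\item[(D3)] If $\Lambda$ is any discrete subgroup of $G$, then $L^2(\Lambda\bs G)$ contains every discrete series representation whose parameter is far enough from the walls. This is the nonvanishing of Poincar\'e series proved by Kassel and Kobayashi \cite[Section 10]{KK}; we allow the bound to depend on $\Lambda$.
\end{itemize}

Let $(X,\mu)$ be ergodic and not essentially transitive, so that every orbit is a null set. Let $G_x$ be the stabilizer of $x$. By (BD), the Lie algebra of $G_x$ is an ideal of $\mathfrak g$ for almost every $x$. By ergodicity, the set of $G$-fixed points is null. So $G_x$ is discrete for almost every $x$.

Let $\pi$ be an integrable representation with finite multiplicity in $L^2(X)$. We claim that, for almost every $x$, it does not occur in $L^2(G_x\bs G)$.

Indeed, let $\sigma_x$ be the image of the finite complex measure $\psi_\pi(g)\,dg$ under the map $g\mapsto xg$. Let $e_1,\dots,e_r$ be an orthonormal basis of the range of $U_X(\psi_\pi)$. For every bounded Borel function $f$ on $X$, we have
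$$\int_Xf\,d\sigma_x=(U_X(\psi_\pi)f)(x)=\sum_{i=1}^re_i(x)\int_Xf\,\overline{e_i}\,d\mu$$
for almost every $x$. Apply this to the indicator functions of a countable algebra which generates the Borel sets. It shows that $\sigma_x$ is absolutely continuous with respect to $\mu$ for almost every $x$. But $\sigma_x$ is carried by the null set $xG$. So $\sigma_x=0$ for almost every $x$.

By Fubini's theorem, almost every $x$ is such that $\sigma_{xh}=0$ for almost every $h\in G$. For such an $x$, the function $\psi_\pi$ acts by zero on $L^2(G_x\bs G)$. In view of (D2), the claim is proved.

There are only countably many discrete series representations. We may therefore choose a point $x$ such that $G_x$ is discrete and $L^2(G_x\bs G)$ contains no integrable representation of finite multiplicity in $L^2(X)$. Theorem~\ref{ThmB} now follows from (D1) and from (D3), applied to $\Lambda=G_x$.

\begin{proof}[Proof of Corollary~\ref{CorC}]
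If $\Gamma$ is a cocompact lattice, then $\Gamma\bs G$ has pure point spectrum with finite multiplicities \cite{GGP}. Conversely, an ergodic $G$-space with this property is essentially transitive, by Theorem~\ref{ThmB}. By (BD), it is a point or a quotient $\Gamma\bs G$ by a lattice. If $\Gamma$ were not cocompact, Eisenstein series would contribute a nonzero continuous part to $L^2(\Gamma\bs G)$; see \cite{Langlands}.
\end{proof}

\section{An example: $\mathrm{PSL}_2(\R)$}\label{S:Ex}

Let $G=\mathrm{PSL}_2(\R)\cong\mathrm{SO}_0(2,1)$. For $j\geq1$, let $\pi_j$ be the holomorphic discrete series representation of weight $2j$. Its multiplicity in $L^2(X)$ is the dimension of the space of square integrable $j$-differentials on $X/K$ which are holomorphic along the orbits.

For a lowest weight unit vector $v$, we have
$$|\langle\pi_j(g)v,v\rangle|=\cosh\bigl(d(go,o)/2\bigr)^{-2j},$$
where $o$ is the point of the hyperbolic plane fixed by $K$. So $\pi_j$ is integrable for $j\geq2$. Fact (D3) is elementary here. After conjugating $\Lambda$, we may assume that $\Lambda\cap K$ is trivial. Then $\sum_{\gamma\in\Lambda}\langle\pi_j(\gamma)v,v\rangle$ tends to $1$ as $j\to\infty$, so the corresponding Poincar\'e series is nonzero for large $j$. Theorem~\ref{ThmB} shows that an ergodic $G$-space is essentially transitive as soon as its space of holomorphic $j$-differentials is finite-dimensional for infinitely many $j$. Nothing has to be assumed about the Laplace spectrum.

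In Theorem~\ref{ThmA}, we may take for $\Gamma$ the fundamental group of any closed hyperbolic surface of genus two. It maps onto the free group of rank two, by killing one generator in each of the two standard pairs. The quotient $X/K$ is a compact space partitioned into hyperbolic surfaces, and $L^2(X/K)$ has an orthonormal basis of eigenfunctions of the Laplacian along these surfaces. Nevertheless, $X$ is not a factor of any inverse limit of homogeneous $G$-spaces. By the Riemann--Roch theorem, $\pi_j$ occurs $(2j-1)[\Gamma:\Gamma_k]$ times in $\cH_k$ for $j\geq2$. It thus has infinite multiplicity in $L^2(X)$, in agreement with Theorem~\ref{ThmB}.

\end{document}
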